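\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\fq{\mathfrak q}
\def\fr{\mathfrak r}
\def\fn{\mathfrak n}
\def\fm{\mathfrak m}
\def\cR{\mathcal R}
\def\cN{\mathcal N}
\def\cK{\mathcal K}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Cones and the local limit theorem on Lie groups]{Exit times from cones and the local limit theorem for random walks with drift on Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random walk on a connected Lie group, whose increments have a continuous, compactly supported density, positive at the identity. No symmetry or centering is assumed. We prove that the density at time $n$ is equivalent to $\psi(g)\rho^n n^{-\alpha}$ as soon as a certain convex cone attached to the Lie algebra is non-empty. The rate $\rho$ is the minimum of a Laplace transform, and $\alpha$ is computed from the exit time of the cone. When the cone is empty, the correction to $\rho^n$ is a stretched exponential, so that no such equivalent can hold.
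\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{General context}
The probability that a random walk with drift remains in a convex cone of $\RR^d$ during $n$ steps is in general exponentially small. Garbit and Raschel \cite{GaRa16} identified the rate as a minimum of the Laplace transform of the increments. The minimum is taken over the dual cone, whereas it is the global one when the endpoint of the walk is prescribed. Their method has two steps. Cram\'er's change of measure at the minimum point extracts the exponential factor, and the new walk is then shown to remain in the cone at a subexponential cost. For centered walks this cost is known exactly, by the work of Denisov and Wachtel \cite{DeWa15,DeWa19}.

We apply this scheme to one of the questions out of which the study of walks in cones grew \cite{Va99}, although its statement mentions no cone. Let $\mu$ be a probability measure on a connected Lie group $G$, and let $\varphi_n$ be the density of $\mu^{*n}$. The \emph{local limit problem} asks for an equivalent of $\varphi_n(g)$ as $n\to\infty$.

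It has been solved for several families of groups. Bougerol \cite{Bo81} treated semisimple groups with finite center, by means of representation theory. Alexopoulos \cite{Al02} treated groups of polynomial growth, by homogenization; for nilpotent groups, see also \cite{Ho19,BeBr23}, where no density is required. Among solvable groups of exponential growth, Bougerol \cite{Bo83} found examples derived from semisimple groups. Le Page and Peign\'e \cite{LPPe97,LPPe99} dealt with the group $\RR^d\rtimes\RR$ of homotheties and with some related cases, using one-dimensional fluctuation theory.

For arbitrary connected Lie groups, the main results are those of Varopoulos \cite{Va96,Va20}. For symmetric $\mu$ with spectral radius $\rho$, he found a dichotomy. The sequence $\rho^{-n}\varphi_n(e)$ decays like $\exp(-cn^{1/3})$ on the groups that he called B. It decays polynomially on all the others, called NB, with an exponent governed by the exit time from a cone. These results are upper and lower estimates. To our knowledge, no equivalent was known for a general $\mu$, even on the affine group of the plane or on the product of two affine groups of the line.
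\begin{quote}
{\it We prove the local limit theorem on every NB group, amenable or not, for walks with an arbitrary drift (Theorem \ref{thm:main}). We also show that these are exactly the connected Lie groups on which a local limit theorem with a polynomial correction holds (Theorem \ref{thm:empty}).}
\end{quote}

\subsection{Preliminary discussion}
\label{subsec:discussion}
Take first for $G$ the product of $d$ affine groups of the line, with the law $(b,s)(b',s')=(b+e^sb',s+s')$ in each coordinate. At time $n$ the walk is at
\begin{equation*}
\Bigl(\sum_{i=1}^n e^{S_{i-1}}b_i,\ S_n\Bigr),
\end{equation*}
where $(S_n)$ is a random walk on $\RR^d$. A return to a compact set forces $S_n$ to be bounded. It is therefore natural to center $(S_n)$ by Cram\'er's transformation, which produces a factor $\rho^n$. Next, if a coordinate of $(S_i)$ reaches a high level $M$, the sum above is bounded only with probability of order $e^{-M}$. The group law thus confines $(S_i)$ to a translate of the negative orthant. An excursion of length $n$ in a cone has probability of order $n^{-p-d/2}$, where $p$ depends on the cone and on the covariance. Such an excursion is far from the boundary except near its two ends, so that only the first and last terms of the sum matter. For $d=1$, this is the idea behind \cite{LPPe97}.

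Two difficulties appear in general. First, $G$ need not be solvable. As in \cite{Gu80,Va96}, we regard the walk as a walk on a cocompact solvable subgroup, with a compact space of internal states. We then remove these states by the splitting technique of \cite{AtNe78,Nu78}, and keep the elapsed time as an additional coordinate. This takes the place of representation theory. Second, $\RR^d$ is replaced by an arbitrary group of polynomial growth, on which the new increments are unbounded. We have to extend the local limit theorem in cones of \cite{DeWa15} to this setting.

\subsection{Groups and random walks considered}
Let $G$ be a connected real Lie group with left Haar measure $\mathrm dg$. We denote by $X_n$ the product of $n$ independent elements of law $\mu=\varphi(g)\,\mathrm dg$, each new factor being placed on the right. We always assume:
\begin{enumerate}[label=(H\arabic*),ref={\rm(H\arabic*)}]
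\item\label{H1} The density $\varphi$ is continuous, has compact support, and $\varphi(e)>0$.
\end{enumerate}

The quotient of $G$ by its solvable radical is semisimple. Let $AN$ be the solvable factor in an Iwasawa decomposition of this quotient, let $Q^\circ$ be its preimage in $G$, and put
\begin{equation*}
Q:=Z(G)\,Q^\circ,
\end{equation*}
where $Z(G)$ is the center of $G$. This is a closed, solvable, cocompact subgroup (Lemma \ref{lem:structure}), with Lie algebra $\fq$. Hence we may write $X_n=q_nx_n$, with $q_n\in Q$ and $x_n$ in a fixed compact set. For $\theta$ in the finite-dimensional space $\Hom(Q,\RR)$ of continuous homomorphisms, set
\begin{equation}
\label{eq:L}
L_\mu(\theta):=\lim_{n\to\infty}\EE[e^{\theta(q_n)}]^{1/n}.
\end{equation}
If $G$ is solvable, then $Q=G$ and $L_\mu(\theta)=\int e^{\theta}\,\mathrm d\mu$ is the ordinary Laplace transform.

\begin{lemma}
\label{lem:L}
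The limit \eqref{eq:L} exists. The function $\log L_\mu$ is convex and has a unique minimum point $\theta^*$. It is analytic near $\theta^*$, and its Hessian at $\theta^*$ is positive definite.
\end{lemma}

By Lie's theorem, the moduli of the eigenvalues of $\Ad(q)$ on $\fq$ are of the form $e^{\chi(q)}$, with $\chi\in\Hom(Q,\RR)$. The non-zero $\chi$ that occur are called the \emph{roots}, and form a finite set $\cR$. Let $V$ be the dual of the linear span of $\cR$, and let $\pi:Q\to V$ be the evaluation map. The cone of our problem is
\begin{equation*}
K:=\{x\in V:\chi(x)<0\text{ for all }\chi\in\cR\}.
\end{equation*}
Varopoulos' condition NB, which depends only on the Lie algebra of $G$, reads:
\begin{enumerate}[label=(H\arabic*),ref={\rm(H\arabic*)},start=2]
\item\label{H2} The cone $K$ is not empty.
\end{enumerate}

The Hessian of Lemma \ref{lem:L}, restricted to the span of $\cR$, defines by duality a Euclidean structure on $V$. Under \ref{H2}, we let $p$ be the degree of homogeneity of the positive harmonic function on $K$ that vanishes on $\partial K$. If there is no root, then $K=V=\{0\}$ and $p=0$.

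Finally, let $R$ be the smallest closed normal subgroup of $Q$ such that $H:=Q/R$ has polynomial growth. We denote by $D$ the growth degree of $H$: its balls of large radius $r$ have volume of order $r^D$.

\subsection{Main results}
Put
\begin{equation*}
\rho:=L_\mu(\theta^*)=\min L_\mu,\qquad \alpha:=p+\frac D2 .
\end{equation*}

\begin{theorem}
\label{thm:main}
Under \ref{H1} and \ref{H2}, there is a continuous function $\psi>0$ on $G$ such that
\begin{equation*}
\lim_{n\to\infty}\rho^{-n}n^{\alpha}\varphi_n(g)=\psi(g),
\end{equation*}
uniformly on compact sets. It satisfies $\psi*\varphi=\varphi*\psi=\rho\psi$.
\end{theorem}

Condition \ref{H2} cannot be weakened. The next statement, which is Varopoulos' theorem when $\mu$ is symmetric, covers all the remaining groups.

\begin{theorem}
\label{thm:empty}
Assume \ref{H1} and $K=\emptyset$. There are $c,C>0$ such that, for $g$ in any given compact set and all large $n$,
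\begin{equation*}
\rho^ne^{-Cn^{1/3}}\leq\varphi_n(g)\leq\rho^ne^{-cn^{1/3}}.
\end{equation*}
\end{theorem}

We do not obtain an equivalent in this second case, and we do not consider measures without a density.

Let us illustrate Theorem \ref{thm:main}. If $G$ has polynomial growth, there is no root, and we find the exponent $D/2$ of \cite{Al02}. If $G$ is semisimple, $K$ is a Weyl chamber and $D$ is the real rank plus the rank of the center. This gives, under \ref{H1}, a probabilistic proof of the convergence in \cite{Bo81}, which also allows an infinite center.

For the group of Subsection \ref{subsec:discussion} with $d=2$, let $\varrho$ be the correlation coefficient of the two coordinates of $S_1$ after Cram\'er's transformation. The cone is a wedge of opening $\arccos(-\varrho)$, and
\begin{equation*}
\alpha=1+\frac{\pi}{\arccos(-\varrho)}.
\end{equation*}
This is the exponent of lattice excursions in the quarter-plane. It varies continuously with $\mu$.

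For the affine group $\RR^d\rtimes\mathrm{GL}_d^+(\RR)$, one finds $K=\{s_1<\dots<s_d<0\}$ and $D=d$, so Theorem \ref{thm:main} applies. When $d\geq2$, this group is neither amenable nor unimodular. Its subgroup $\RR^d\rtimes\mathrm{SL}_d(\RR)$ has an empty cone and falls under Theorem \ref{thm:empty}.

\subsection{Plan of the paper}
Section \ref{sec:proof} proves Lemma \ref{lem:L} and derives Theorem \ref{thm:main} from a local limit theorem in cones, Proposition \ref{prop:cone}. Section \ref{sec:empty} proves Theorem \ref{thm:empty}. The estimates on groups of polynomial growth come last: Section \ref{sec:free} deals with the unconstrained walk, and Section \ref{sec:cone} proves Proposition \ref{prop:cone}.

Throughout, $c$ and $C$ are positive constants that may change from line to line. On a group, $|\cdot|$ is the word length for a symmetric compact generating neighborhood of $e$. On a quotient we use the image of this neighborhood.

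\section{Proof of the main theorem}
\label{sec:proof}

\subsection{The solvable subgroup}
The roots vanish on $Z(G)$, so they are determined by their differentials on $\fq$. In particular $\pi$ is open and onto. Choose $\xi_0\in\fq$ at which the roots take distinct non-zero values, all negative if \ref{H2} holds. For $\chi\in\cR\cup\{0\}$, let $\fq_\chi$ be the sum of the real generalized eigenspaces of $\ad\xi_0$ for the eigenvalues with real part $\chi(\xi_0)$. Real parts add under brackets. Therefore $\fq_0$ is a subalgebra which normalizes each $\fq_\chi$, and the subalgebra $\fr$ generated by the $\fq_\chi$, $\chi\in\cR$, is an ideal. It is contained in $[\fq,\fq]$, so its elements are $\ad$-nilpotent and the roots vanish on it.

\begin{lemma}
\label{lem:structure}
The subgroup $Q$ is closed and cocompact, and $R$ is the closure of $\exp\fr$. Under \ref{H2}, $R$ is a simply connected nilpotent group with Lie algebra $\fr$, we have $Q=R\rtimes H$, and
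\begin{equation}
\label{eq:Ad}
\Vert\Ad(h)|_\fr\Vert\leq C(1+|h|)^C\max_{\chi\in\cR}e^{\chi(h)},\qquad h\in H.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the quotient of $G$ by its radical. The subgroup $Z(\Sigma)\times AN$ is closed and cocompact in $\Sigma$, and $Z(\Sigma)$ is discrete and finitely generated. The image of a Levi subgroup of $G$ under $\Ad$ is linear and semisimple, so it has a finite center. Hence the image of $Z(G)$ has finite index in $Z(\Sigma)$. It follows that $Q$ is closed and cocompact, and that it has a subgroup of finite index of the form $Q^\circ\times\ZZ^k$.

A connected Lie group has polynomial growth if and only if all eigenvalues in the adjoint representation of its Lie algebra are imaginary \cite{Gu73,Je73}. A quotient of $Q^\circ$ has this property exactly when the Lie algebra of the kernel contains all the $\fq_\chi$, $\chi\in\cR$. This identifies $R$.

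Assume \ref{H2}, so that $\fq=\fr\rtimes\fq_0$. Suppose first that $G$ is simply connected. Then so is $Q^\circ$, and $Q^\circ=R\rtimes H^\circ$, where $H^\circ$ has Lie algebra $\fq_0$. Conjugation by $\exp\xi_0\in H^\circ$ fixes no element of $R$ except $e$, whence $Z(G)\cap Q^\circ\subset H^\circ$. Thus $Z(G)H^\circ$ is a closed complement of $R$ in $Q$. The general case follows on dividing by a discrete central subgroup.

Finally, $H$ preserves each $\fq_\chi$. On the complexification of this space, the maps $e^{-\chi(h)}\Ad(h)$ are simultaneously triangular, with diagonal entries of modulus one. The norm of a product of $k$ bounded matrices of this form is at most polynomial in $k$. This gives \eqref{eq:Ad}.
\end{proof}

The next lemma is the reason why the cone appears.

\begin{lemma}
\label{lem:penalty}
Let $\xi$ be uniform in the unit ball of $\fr$. For all $g,g'\in Q$, $\chi\in\cR$ and $r\geq1$,
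\begin{equation*}
\PP[\,|g\exp(\xi)g'|\leq r\,]\leq e^{Cr-\chi(g)}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $\chi(g)>0$ and that the event occurs for some value $\xi_1$ of $\xi$. Let $\zeta$ be the Campbell--Hausdorff product of $\xi$ and $-\xi_1$. It is bounded, and $\xi\mapsto\zeta$ preserves Lebesgue measure. On our event, $\exp(\Ad(g)\zeta)$ has length at most $2r$. Its adjoint is then a unipotent matrix of norm at most $e^{Cr}$. Taking its logarithm gives $\Vert\ad(\Ad(g)\zeta)\Vert\leq e^{Cr}$.

On the other hand, $\Ad(g)$ has an eigenvalue of modulus $e^{\chi(g)}$ on $\fr/(\fr\cap\ker\ad)$. So the linear map $\zeta\mapsto\ad(\Ad(g)\zeta)$ has norm at least $ce^{\chi(g)}$. Hence $\zeta$ lies in a bounded part of a slab of width $e^{Cr-\chi(g)}$.
\end{proof}

\subsection{Cram\'er's formula}
Since $G$ is connected, \ref{H1} implies that $\varphi_m$ is positive on any given compact set for all large $m$.

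Fix $\theta\in\Hom(Q,\RR)$. The continuous functions $f$ on $G$ with $f(qg)=e^{\theta(q)}f(g)$ form a Banach space, for the supremum norm on a compact set meeting every coset $Qg$. This space contains positive functions. The operator $Pf(g)=\int f(gg')\mu(\mathrm dg')$ is compact on it, by Ascoli's theorem. Some power of $P$ sends non-zero non-negative functions to positive ones. By the Krein--Rutman theorem, $P$ has a positive eigenfunction $\phi_\theta$, which we normalize by $\phi_\theta(e)=1$. The ratio $\phi_\theta(X_n)/e^{\theta(q_n)}$ is bounded above and below. So the limit \eqref{eq:L} exists and equals the eigenvalue.

By H\"older's inequality, $\log L_\mu$ is convex. Let $B$ be a compact neighborhood of $e$ in $G$, and take $m$ large. For $g\in B$ and $q\in Q$ with $|q|\leq1$,
\begin{equation*}
L_\mu(\theta)^m\phi_\theta(g)\geq c\int_{qB}\phi_\theta=ce^{\theta(q)}\int_B\phi_\theta,
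\end{equation*}
where $c$ does not depend on $\theta$. Integrating over $B$, we see that $L_\mu(\theta)\to\infty$ as $\theta\to\infty$. So a minimum point $\theta^*$ exists.

Put $\phi=\phi_{\theta^*}$. Let $\PP_*$ be the law of the Markov chain started at $e$ with kernel $P_*f=P(\phi f)/(\rho\phi)$. This kernel commutes with left translations by $Q$, and Cram\'er's formula takes the form
\begin{equation}
\label{eq:cramer}
\EE[f(X_n)]=\rho^n\,\EE_*[(f/\phi)(X_n)].
\end{equation}

\subsection{Regeneration and proof of Lemma \ref{lem:L}}
\label{subsec:regeneration}
Let $F\ni e$ be a relatively compact set of representatives of $Q\backslash G$, made of finitely many pieces of smooth local sections. We now take $x_n\in F$ in the decomposition $X_n=q_nx_n$. Let $\lambda$ be the lift to $F$ of a smooth probability measure on $Q\backslash G$. Let $\beta$ be the law of $\exp(\xi)u$, where $\xi$ is as in Lemma \ref{lem:penalty}, and $u$ is independent of $\xi$ and uniform in a large ball of $Q$. We take this ball so large that the density of $\beta$ is bounded below on the ball of radius $3$.

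The measure $\beta*\lambda$ has a bounded, compactly supported density on $G$. Replace $\mu$ by $\mu^{*m}$, where $m$ is any sufficiently large integer. This replaces $L_\mu$ by $L_\mu^m$ and changes neither $\phi$ nor $\alpha$; we return to the original measure in Subsection \ref{subsec:end}. There is then an integer $\ell\geq3$ such that
\begin{equation*}
P_*(x,\cdot)\geq\frac2\ell\,\beta*\lambda,\qquad x\in F.
\end{equation*}

We realize the chain as follows. Before each step, toss a coin with probability of success $1/\ell$. After a success, move from $qx$ to $qax'$, where $a$ and $x'$ are independent with laws $\beta$ and $\lambda$. After a failure, use the remaining part of the kernel, which still dominates a multiple of $\beta*\lambda$. Let $\sigma_1<\sigma_2<\cdots$ be the times of the successes, and put
\begin{equation*}
g_i:=q_{\sigma_i-1}^{-1}\,q_{\sigma_{i+1}-1},\qquad t_i:=\sigma_{i+1}-\sigma_i-\ell.
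\end{equation*}
The pairs $(g_i,t_i)$ are independent and identically distributed. When dealing with them we drop the subscript of $\PP_*$. Let $h_i$ be the image of $g_i$ in $H$, and set
\begin{equation*}
Q_k:=g_1\cdots g_k,\qquad H_k:=h_1\cdots h_k,\qquad S_k:=\pi(H_k),\qquad T_k:=t_1+\dots+t_k.
\end{equation*}
Then $\Gamma_k:=(H_k,T_k)$ is a random walk on the group $\Gamma:=H\times\ZZ$, which is unimodular and has growth degree $\delta:=D+1$. We shall use three properties.
\begin{enumerate}[label=(P\arabic*),ref={\rm(P\arabic*)}]
\item\label{P1} We have $g_i=\exp(\xi_i)g_i'$, with $\xi_i$ uniform in the unit ball of $\fr$ and independent of $(g_i',t_i)$. The variable $t_i+\ell$ is geometric with mean $\ell$, and $|g_i|\leq C(t_i+\ell)$.
\item\label{P2} The variable $\Gamma_1$ has a density $\omega$, which is bounded below on the ball of radius $2$ and satisfies $\omega(\gamma)\leq Ce^{-c|\gamma|}$.
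\item\label{P3} The image of $\Gamma_1$ under any element of $\Hom(\Gamma,\RR)$ is centered. The covariance of $S_1$ is a positive multiple of the identity.
\end{enumerate}
Property \ref{P1} and the upper bound in \ref{P2} hold because $g_i$ is the product of an independent factor of law $\beta$ and of $t_i+\ell-1$ bounded steps. The lower bound holds because, for $|t|\leq2$, the law of $g_1$ on $\{t_1=t\}$ dominates a multiple of $\beta^{*(\ell+t)}$. We prove \ref{P3} below.

Decompose the path at the first success and at the last success up to time $n$. For Borel $f\geq0$, this gives
\begin{equation}
\label{eq:renewal}
\EE_*[f(X_n)]=\EE_*[f(X_n),\sigma_1>n]+\int\sum_{k\geq0}\EE[f(qQ_ky),\,T_k=n-s-\ell k]\;\eta(\mathrm dq,\mathrm dy,\mathrm ds).
\end{equation}
Here $q\in Q$ and $y\in G$ are the initial and final pieces, and $s$ is their total duration. The measure $\eta$ does not depend on $n$, and gives mass $s\ell^{-1}(1-1/\ell)^{s-1}$ to the duration $s$. Both $q$ and the $Q$-component of $y$ have length at most $Cs$. The term of index $k$ corresponds to $k+1$ successes. So, for bounded $f$, the first term and the indices $k\notin[n/(2\ell),2n/\ell]$ contribute $O(e^{-cn})$.

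\begin{proof}[End of the proof of Lemma \ref{lem:L}, and proof of \ref{P3}]
Put $\Lambda(\theta)=\log(L_\mu(\theta^*+\theta)/\rho)$. By \eqref{eq:cramer}, the series $\sum_nz^n\EE_*[e^{\theta(q_n)}]$ has radius of convergence $e^{-\Lambda(\theta)}$. By \eqref{eq:renewal}, it equals
\begin{equation*}
A(\theta,z)+B(\theta,z)\sum_{k\geq0}\EE[e^{\theta(g_1)}z^{t_1+\ell}]^k,
\end{equation*}
where $A$ and $B$ are finite and positive for $(\theta,z)$ near $(0,1)$. Hence, for small $\theta$,
\begin{equation*}
\EE[e^{\theta(g_1)-(t_1+\ell)\Lambda(\theta)}]=1.
\end{equation*}
By the implicit function theorem, $\Lambda$ is analytic near $0$. Since $0$ is a minimum point, differentiating once gives $\EE[\theta(g_1)]=0$. Differentiating twice shows that the Hessian is $\theta\mapsto\EE[\theta(g_1)^2]/\ell$. This form is positive definite, because the support of $g_1$ generates $Q$. Convexity now gives the uniqueness of $\theta^*$. As $\EE[t_1]=0$, we have also proved \ref{P3}.
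\end{proof}

\subsection{A local limit theorem on the solvable subgroup}
Assume \ref{H2} until the end of this section. For $x\in K$, let
\begin{equation*}
\tau_x:=\inf\{k\geq1:x+S_k\notin K\},
\end{equation*}
and let $\omega_k^x$ be the density of $\Gamma_k$ on the event $\{\tau_x>k\}$. For $k>2l$, let $E_{k,l}$ be the event that
\begin{align*}
|g_i|&\leq\max\{l,\min(i,k+1-i)\}^{1/10}&&\text{for all }1\leq i\leq k,\\
\chi(S_i)&\leq-\min(i,k-i)^{1/5}&&\text{for all }l\leq i\leq k-l\text{ and }\chi\in\cR.
\end{align*}
The following result is proved in Section \ref{sec:cone}. Note that $\alpha+1/2=p+\delta/2$.

\begin{proposition}
\label{prop:cone}
Let $x\in K$.
\begin{enumerate}[label={\rm(\arabic*)}]
\item With $C$ independent of $x$, $h$, $j$ and $k$,
\begin{equation*}
k^{\alpha+1/2}\omega_k^x(h,j)\leq C(1+|x|)^p(1+|x+\pi(h)|)^p(1+j^2/k)^{-1}.
\end{equation*}
\item If $x+\pi(h)\in K$ and $z\in\RR$, then $k^{\alpha+1/2}\omega_k^x(h,j)$ has a positive limit as $k\to\infty$ and $j/\sqrt k\to z$.
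\item For each $r\geq1$, there is a sequence $\varepsilon_l\to0$ such that, for all $k>2l$ and $j\in\ZZ$,
\begin{equation*}
k^{\alpha+1/2}\,\PP[\tau_x>k,\,|H_k|\leq r,\,T_k=j,\,E_{k,l}^c]\leq\varepsilon_l.
\end{equation*}
\end{enumerate}
\end{proposition}

We use it to study, for continuous $f$ with compact support in $Q$, the quantity
\begin{equation*}
u_k(j;f):=k^{\alpha+1/2}\,\EE[f(Q_k),\,T_k=j].
\end{equation*}

\begin{proposition}
\label{prop:Q}
If $f$ is supported in the ball of radius $r\geq1$, then
\begin{equation}
\label{eq:dom}
|u_k(j;f)|\leq Cr^C\Vert f\Vert_\infty(1+j^2/k)^{-1}.
\end{equation}
Moreover, for each $z\in\RR$ there is a non-zero Radon measure $\nu_z$ on $Q$ such that $u_k(j;f)\to\nu_z(f)$ as $k\to\infty$ and $j/\sqrt k\to z$.
\end{proposition}

\begin{proof}
\emph{Step 1: the walk stays in a translate of $K$.} Choose $v\in K$ with $\chi(v)\leq-1$ for every root. Let $M_k$ be the least integer $M\geq1$ such that $\tau_{Mv}>k$. If $M_k=M\geq2$, then $\chi(S_i)\geq M-1$ for some root and some $i\leq k$. If in addition $|H_k|\leq r$ and $M>Cr$, then $i<k$.

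The path $(\Gamma_i)$ does not depend on the $\xi$'s of \ref{P1}. We may therefore condition on all the variables except $\xi_{i+1}$, and apply Lemma \ref{lem:penalty} with $g=Q_i$. Together with Proposition \ref{prop:cone}(1), this gives, for all $M\geq1$,
\begin{align*}
\PP[|Q_k|\leq r,\,T_k=j,\,M_k=M]
&\leq\min(1,e^{Cr-M})\,\PP[\tau_{Mv}>k,\,|H_k|\leq r,\,T_k=j]\\
&\leq C\min(1,e^{Cr-M})\,\frac{(M+r)^{2p}r^D}{k^{\alpha+1/2}(1+j^2/k)}.
\end{align*}
Summing over $M$ proves \eqref{eq:dom}. It also shows that the contribution of $\{M_k>M\}$ to $u_k(j;f)$ tends to $0$ as $M\to\infty$, uniformly in $k$ and $j$. It is thus enough to prove, for fixed $x\in K$, the convergence of
\begin{equation}
\label{eq:fixedx}
k^{\alpha+1/2}\,\EE[f(Q_k),A_k],\qquad A_k:=\{\tau_x>k,\,|H_k|\leq r,\,T_k=j\}.
\end{equation}
From now on the constants may depend on $x$ and $r$.

\emph{Step 2: only the two ends matter.} Write $g_i=b_ih_i$ in $R\rtimes H$, and put $b_i'=H_{i-1}b_iH_{i-1}^{-1}$, so that $Q_k=b_1'\cdots b_k'H_k$. Erasing the $b_i$ in the middle gives
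\begin{equation*}
Q_{k,l}:=(g_1\cdots g_l)(h_{l+1}\cdots h_{k-l})(g_{k-l+1}\cdots g_k).
\end{equation*}
We have $Q_k=aa'a^{-1}Q_{k,l}$, with $a=b_1'\cdots b_l'$ and $a'=b_{l+1}'\cdots b_{k-l}'$.

In the nilpotent group $R$, if the logarithms of some elements have norms summing to $s$, the logarithm of their product has norm at most $C(s+s^C)$. In particular $\Vert\log b_i\Vert\leq e^{C|g_i|}$. Let us work on $A_k\cap E_{k,l}$, and put $\bar\imath=\min(i,k+1-i)$. Counting from the nearer end of the path, we get $|H_{i-1}|\leq r+\max(l,\bar\imath)^2$. Then \eqref{eq:Ad} yields
\begin{equation*}
\Vert\log b_i'\Vert\leq
\begin{cases}
\exp(Cl^{1/10})&\text{if }\bar\imath\leq l,\\
\exp(-\bar\imath^{\,1/5}+C\bar\imath^{\,1/10})&\text{if }\bar\imath>l.
\end{cases}
\end{equation*}
Since $\Ad(a)$ is polynomial in $\log a$, it follows that $\Vert\log(aa'a^{-1})\Vert\leq\exp(-l^{1/5}/2)$ for large $l$.

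Now $f$ is uniformly continuous, and $\PP[A_k]\leq Ck^{-\alpha-1/2}$. By Proposition \ref{prop:cone}(3), replacing $Q_k$ by $Q_{k,l}$ in \eqref{eq:fixedx} therefore creates an error that tends to $0$ as $l\to\infty$, uniformly in $k>2l$ and $j$.

\emph{Step 3: convergence.} Fix $l$, and condition on the first $l$ and the last $l$ increments. Let $Q'$ be the product of the last $l$ elements $g_i$, and $T'$ the sum of the last $l$ integers $t_i$. The conditional expectation of $f(Q_{k,l})\mathbf 1_{A_k}$ is
\begin{equation*}
\mathbf 1_{\{\tau_x>l\}}\int_Hf(Q_lhQ')\,I(h)\,\omega_{k-2l}^{x+S_l}(h,j-T_l-T')\,\mathrm dh,
\end{equation*}
where $I(h)$ indicates that the last $l$ steps, started at $x+S_l+\pi(h)$, stay in $K$. The law of the conditioning variables does not depend on $k$. After multiplication by $k^{\alpha+1/2}$, the integrand converges, by Proposition \ref{prop:cone}(2). It vanishes outside a two-sided translate of the ball of radius $r$. By Proposition \ref{prop:cone}(1), it is bounded by a polynomial in the lengths of the $2l$ increments. Dominated convergence gives a limit for each $l$. By Steps 1 and 2, $u_k(j;f)$ converges. Its limit is a positive linear form in $f$, that is, a Radon measure $\nu_z$.

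\emph{Step 4: the limit is not zero.} By Proposition \ref{prop:cone}(2), $\liminf k^{\alpha+1/2}\PP[A_k]>0$. By (3), the same holds for $A_k\cap E_{k,l}$, if $l$ is fixed large enough. On this event, the bounds of Step 2 show that $Q_k$ lies in a compact set independent of $k$. Hence $\nu_z\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{subsec:end}
Let $f$ be continuous with compact support in $G$, and put $f_{q,y}(g)=(f/\phi)(qgy)$ for $g\in Q$. By \eqref{eq:cramer} and \eqref{eq:renewal},
\begin{equation*}
\rho^{-n}n^\alpha\,\EE[f(X_n)]=o(1)+\int\sum_{n/(2\ell)\leq k\leq2n/\ell}\Bigl(\frac nk\Bigr)^{\alpha}\,\frac{u_k(n-s-\ell k;f_{q,y})}{\sqrt k}\;\eta(\mathrm dq,\mathrm dy,\mathrm ds).
\end{equation*}
For fixed $(q,y,s)$, the sum is a Riemann sum in the variable $z=(n-s-\ell k)/\sqrt{n/\ell}$. By Proposition \ref{prop:Q} and dominated convergence, it tends to $\ell^{\alpha-1}\int\nu_z(f_{q,y})\,\mathrm dz$. The function $f_{q,y}$ is supported in a ball of radius $Cs$. So, by \eqref{eq:dom}, the sum is at most $Cs^C$, which is $\eta$-integrable. We conclude that $\rho^{-n}n^\alpha\mu^{*n}$ converges vaguely to a non-zero Radon measure.

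Let us return to the original $\mu$. We have proved this convergence along the multiples of $m$, for every large $m$. The limits for $m$ and $m+1$ agree, as one sees along common multiples; call them $\nu$. Since $\mu$ has compact support, $\nu*\mu^{*m}=\rho^m\nu$ and $\nu*\mu^{*(m+1)}=\rho^{m+1}\nu$. Hence $\nu*\mu=\rho\nu$, and the convergence holds along all the integers. It also gives $\mu*\nu=\rho\nu$.

Finally, $\varphi_{n+1}(g)=\int\varphi(y^{-1}g)\mu^{*n}(\mathrm dy)$, and $\varphi$ is uniformly continuous. So $\rho^{-n}n^\alpha\varphi_n$ converges locally uniformly to a continuous density $\psi$ of $\nu$. The relation $\psi*\varphi=\rho\psi$ and the assumption $\varphi(e)>0$ show that the zero set of $\psi$ is open. As $G$ is connected and $\nu\neq0$, this set is empty.\qed

\section{The case of an empty cone}
\label{sec:empty}

We prove Theorem \ref{thm:empty}, using the construction of Subsection \ref{subsec:regeneration}, which does not require \ref{H2}. Put $M=\lceil n^{1/3}\rceil$.

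\begin{proof}[Proof of the upper bound]
By \eqref{eq:cramer} and a convolution with a bounded power of $\varphi$, it suffices to show that $\PP_*[X_n\in B]\leq e^{-cM}$ for compact $B$ and large $n$. Fix a small $\varepsilon>0$. In \eqref{eq:renewal}, the terms with $s>\varepsilon M$ or $k\notin[n/(2\ell),2n/\ell]$ contribute at most $e^{-cM}$. In the others, $|Q_k|\leq C\varepsilon M$. As in Step 1 above, Lemma \ref{lem:penalty} gives
\begin{equation*}
\PP[|Q_k|\leq C\varepsilon M]\leq e^{-M/2}+\PP[\chi(S_i)\leq M\text{ for all }\chi\in\cR\text{ and }i<k].
\end{equation*}
Since $K$ is empty, some non-trivial combination of the roots with non-negative coefficients vanishes. Let $\chi$ be a root occurring in it. On the last event, the non-degenerate real walk $\chi(S_i)$ remains in $[-CM,M]$. By the central limit theorem on blocks of $M^2$ steps, this has probability at most $e^{-ck/M^2}\leq e^{-cM}$. Summing over $k$ concludes the proof.
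\end{proof}

\begin{proof}[Proof of the lower bound]
Proposition \ref{prop:free} below shows that the density of $\Gamma_{M^2}$ is at least $cM^{-\delta}$ on the ball of radius $2M$, and that $\max_{i\leq M^2}|\Gamma_i|/M$ is tight. So, from any point of the ball of radius $M$, the walk has probability at least $c$ of being in this ball after $M^2$ steps, without having left the ball of radius $CM$. Consequently, $|H_k|\leq CM$ for all $k\leq n$, with probability at least $e^{-CM}$. If $C'$ is large, we lose at most half of this probability by also requiring that $\sigma_1$ and the next $n$ intervals between successes be shorter than $C'M$.

The group $R$ is the exponential radical of $Q^\circ$. It is strictly exponentially distorted \cite{Gu80,Os02,Co08}: if $|b|_R$ is its own word length, then $1+|b|$ is comparable to $\log(2+|b|_R)$ for $b\in R$. The length $|b|$ may be taken in $Q^\circ$ or in $Q$, because $Q$ is virtually $Q^\circ\times\ZZ^k$.

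On the above event, lift $H_i$ to $\widetilde H_i\in Q$ of length at most $CM$, with $\widetilde H_0=e$. Then $Q_k\widetilde H_k^{-1}$ is the product of the $k\leq n$ elements $\widetilde H_{i-1}g_i\widetilde H_i^{-1}$ of $R$, each of length $O(M)$ in $Q$. Its length in $R$ is at most $ne^{CM}$, and therefore $|Q_k|\leq CM$. It follows that $|X_j|\leq CM$ in $G$ for all $j\leq n$. Since $\phi(g)\leq e^{C|g|}$, formula \eqref{eq:cramer} gives
\begin{equation*}
\PP[|X_j|\leq CM]\geq\rho^je^{-CM},\qquad j\leq n.
\end{equation*}
For the original measure, this holds when $j$ is a multiple of $m$. By \ref{H1}, $\varphi_i\geq e^{-Ci}$ on the ball of radius $ci$, for large $i$. It remains to write $\varphi_n(g)=\EE[\varphi_{n-j}(X_j^{-1}g)]$, with $n-j$ of the order of a large multiple of $M$.
\end{proof}

\section{Random walks on groups of polynomial growth}
\label{sec:free}

This section studies the densities $\omega_n$ of $\Gamma_n$. For compactly supported densities on connected groups, the results are essentially those of Alexopoulos \cite{Al02}. They also build on the Nash inequality method of \cite{VSC92} and on the central limit theorem of \cite{Ra78}. Our increments are unbounded and $\Gamma$ is disconnected, so we give proofs. Only \ref{P2} and \ref{P3} are used. Everything therefore applies as well to the reversed walk $(\check\Gamma_n)$, with density $\omega(\gamma^{-1})$.

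\begin{lemma}
\label{lem:nash}
For all $n\geq1$ and $\gamma,\gamma'\in\Gamma$,
\begin{equation*}
\omega_n(\gamma)\leq Cn^{-\delta/2},\qquad|\omega_n(\gamma\gamma')-\omega_n(\gamma)|\leq C|\gamma'|\,n^{-(\delta+1)/2}.
\end{equation*}
\end{lemma}

\begin{proof}
The formula $d_n(y,y')=\Vert\omega_n(\cdot\,y^{-1})-\omega_n(\cdot\,y'^{-1})\Vert_2$ defines a right-invariant pseudo-distance, and
\begin{equation*}
e_n:=\Vert\omega_n\Vert_2^2-\Vert\omega_{n+1}\Vert_2^2=\frac12\iint d_n(y,y')^2\omega(y)\omega(y')\,\mathrm dy\,\mathrm dy'.
\end{equation*}
For $|\gamma|\leq1$, average the inequality $d_n(\gamma,e)\leq d_n(\gamma y,y')+d_n(y',y)$ over $y,y'$ in the unit ball. By \ref{P2}, we obtain $d_n(\gamma,e)\leq C\sqrt{e_n}$. Hence $d_n(\gamma,e)\leq C|\gamma|\sqrt{e_n}$ for all $\gamma$.

Comparing $\omega_n$ with the average of its translates over the ball of radius $r\geq1$ gives
\begin{equation*}
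\Vert\omega_n\Vert_2\leq Cr\sqrt{e_n}+Cr^{-\delta/2}.
\end{equation*}
Take for $r$ a large multiple of $\Vert\omega_n\Vert_2^{-2/\delta}$. Then $e_n\geq c\Vert\omega_n\Vert_2^{2+4/\delta}$, whence $\Vert\omega_n\Vert_2^2\leq Cn^{-\delta/2}$. For $n\geq3$, it follows that $e_k\leq Cn^{-1-\delta/2}$ for some $k\in[n/3,2n/3]$. Both bounds now result from the Cauchy--Schwarz inequality in $\omega_n=\omega_{n-k}*\omega_k$.
\end{proof}

We now describe $\Gamma$ at large scales. By Losert's theorem \cite{Lo01,Lo20}, a compactly generated locally compact group of polynomial growth admits a continuous homomorphism, with compact kernel and closed cocompact image, into a group $\cN\rtimes\cK$. Here $\cN$ is a simply connected nilpotent Lie group and $\cK$ is a compact group of automorphisms. Apply this to $H$, and take the product with the inclusion $\ZZ\subset\RR$. We obtain such a homomorphism $\gamma\mapsto(Y(\gamma),\kappa(\gamma))$ for $\Gamma$, with $\kappa$ trivial on $\ZZ$. We may assume that $\kappa(\Gamma)$ is dense in $\cK$.

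Identify $\cN$ with its Lie algebra $\fn=\fm_1\oplus\fm_2\oplus\cdots$, where the $\fm_i$ are $\cK$-invariant successive complements in the lower central series, and the factor $\RR$ lies in $\fm_1$. Write $Y=\sum Y_i$ accordingly. The group $\Gamma$ acts properly and cocompactly on $\cN$. So the usual estimate of the distance in a nilpotent group \cite{Gu73} gives $\delta=\sum i\dim\fm_i$ and
\begin{equation}
\label{eq:norm}
1+|\gamma|\asymp1+\max_i\Vert Y_i(\gamma)\Vert^{1/i}.
\end{equation}
Put $\Delta_n\gamma:=\sum n^{-i/2}Y_i(\gamma)$. Under these dilations, the Campbell--Hausdorff law converges to a graded group law $\star$ on $\fn$, whose Lie algebra is generated by $\fm_1$. For $|\gamma|,|\gamma'|=O(\sqrt n)$, we thus have
\begin{equation}
\label{eq:product}
\Delta_n(\gamma\gamma')=\Delta_n\gamma\star\kappa(\gamma)\Delta_n\gamma'+o(1).
\end{equation}
Moreover, for a suitable normalization of Lebesgue measure and all continuous $f$ with compact support,
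\begin{equation}
\label{eq:haar}
n^{-\delta/2}\int_\Gamma f(\Delta_n\gamma)\,\mathrm d\gamma\longrightarrow\int_\fn f(u)\,\mathrm du.
\end{equation}
Indeed, there is a continuous $w\geq0$ with compact support such that $\int w(\gamma^{-1}y)\,\mathrm d\gamma=1$ for all $y\in\cN$. Then $\int f(y)\,\mathrm dy=\iint w(y)f(\gamma y)\,\mathrm d\gamma\,\mathrm dy$, and it suffices to apply this identity to the dilates of $f$.

We also use the following case of Bony's maximum principle \cite{Bon69}. Consider a diffusion with generator $\frac12\sum_{i\geq1}Z_i^2+Z_0$, where the smooth vector fields $Z_i$, $i\geq1$, and their brackets span the tangent space at each point. When it is killed outside a connected open set, its transition density is smooth and positive in that set.

\begin{proposition}
\label{prop:free}
The following statements hold.
\begin{enumerate}[label={\rm(\arabic*)}]
\item For every $a\geq0$, we have $\EE[|\Gamma_n|^a]\leq C_an^{a/2}$ and $\omega_n(\gamma)\leq C_an^{-\delta/2}(1+|\gamma|/\sqrt n)^{-a}$.
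\item The process $(\Delta_n\Gamma_{\lfloor nt\rfloor})_{t\geq0}$ converges in law to a left-invariant diffusion $W$ on $(\fn,\star)$, whose law is $\cK$-invariant. Its generator is $\frac12\sum_{i\geq1}Z_i^2+Z_0$, where the $Z_i$, $i\geq1$, span $\fm_1$, and $Z_0\in\fm_2$.
\item The variable $W_t$ has a positive continuous density $v_t$. If $k/n\to t>0$ and $\Delta_n\gamma_n\to u$, then $n^{\delta/2}\omega_k(\gamma_n)\to v_t(u)$.
\item Each $\chi\in\Hom(\Gamma,\RR)$ is a $\cK$-invariant linear function of $Y_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $y=Y(\Gamma_1)$. The projection of $Y_1$ on the $\cK$-fixed vectors of $\fm_1$ is a homomorphism, so it is centered by \ref{P3}. On the invariant complement of these vectors, $I-\EE[\kappa(\Gamma_1)]$ is invertible, by strict convexity of an invariant Euclidean norm. Conjugating our homomorphism by $b\in\fm_1$ adds $b-\kappa(\gamma)b$ to $Y_1(\gamma)$, and does not affect scaling limits. We may therefore assume $\EE[y_1]=0$.

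\emph{Proof of} (1). We have $Y(\Gamma_{j+1})=Y(\Gamma_j)\cdot y'$, where, given the past, $y'$ has the law of $\kappa(\Gamma_j)y$. Give weight $i$ to the coordinates of $\fm_i$. The increment of $Y_i(\Gamma_j)$ is a sum of monomials in $Y(\Gamma_j)$ and $y'$, of total weight at most $i$, all of which involve $y'$. We show by induction on $i$ that $Y_i(\Gamma_n)$ is $O(n^{i/2})$ in every $L^a$. Let $j<n$. The monomials of weight one in $y'$ are martingale differences, of norm $O(n^{(i-1)/2})$. The others have norm $O(n^{(i-2)/2})$. The inequalities of Burkholder and Minkowski complete the induction, and \eqref{eq:norm} gives the moment bound.

If $\Gamma_n=\gamma$, one of the two halves of the walk has length at least $|\gamma|/2$. Apply the moment bound to that half, and Lemma \ref{lem:nash} to the other. This gives the bound on $\omega_n$.

\emph{Proof of} (2) \emph{and} (3). The moment bound with $a=4$, Kolmogorov's criterion and \eqref{eq:product} show that the processes are tight, with continuous limit points. Let $f$ be smooth with compact support, and put $U_j=\Delta_n\Gamma_j$. As $\EE[y_1]=0$, Taylor's formula gives, uniformly for bounded $U_j$,
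\begin{equation*}
\EE[f(U_{j+1})-f(U_j)\mid\Gamma_j]=\frac1n\mathcal L_{\kappa(\Gamma_j)}f(U_j)+o\Bigl(\frac1n\Bigr),\qquad\mathcal L_\kappa:=\EE\Bigl[\frac12(\kappa y_1)^2+\kappa y_2\Bigr].
\end{equation*}
Here vectors are read as left-invariant fields for $\star$. The support of the walk $\kappa(\Gamma_j)$ generates a dense subgroup of $\cK$. So the time averages of a continuous function along this walk converge in probability to its Haar mean, uniformly in the starting point. Average over long blocks of fixed length, on which $U_j$ varies by $o(1)$. We find that each limit point solves the martingale problem for $\int_\cK\mathcal L_\kappa\,\mathrm d\kappa$. This operator is $\cK$-invariant and has the stated form, with $Z_i\in\fm_1$. The solution $W$ is unique: its component $W^{(1)}$ in $\fm_1$ is a centered Brownian motion, and the others are obtained from $W^{(1)}$ by successive integrations.

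By Lemma \ref{lem:nash}, \eqref{eq:norm} and \eqref{eq:product}, the functions $n^{\delta/2}\omega_k(\gamma)$ are uniformly bounded and asymptotically equicontinuous in the variable $\Delta_n\gamma$. The sets $\Delta_n\Gamma$ become dense in $\fn$. By Ascoli's argument, every subsequence has a further subsequence which converges locally uniformly to a continuous function on $\fn$. By \eqref{eq:haar}, this function is a density of $W_t$, so it does not depend on the subsequence. In particular $W^{(1)}$ is non-degenerate, which means that the $Z_i$ span $\fm_1$. Bony's principle then gives $v_t>0$.

\emph{Proof of} (4). The proof of convergence in (2) applies to the pair $(Y,\chi)$, with values in $\cN\times\RR$. It gives a limit $(W,B)$, in which $(W^{(1)},B)$ is a centered Brownian motion. Write $B=\Phi(W^{(1)})+B'$, with $\Phi$ linear and $B'$ independent of $W^{(1)}$, hence of $W$. The form $\Phi$ is $\cK$-invariant, because the law of $(W,B)$ is. Since $|\chi(\gamma)|\leq C|\gamma|$, estimate \eqref{eq:norm} bounds $|B_1|$ by a continuous function of $W_1$. This forces $B'=0$. So the homomorphism $\chi-\Phi\circ Y_1$ has mean and variance zero at $\Gamma_1$. By \ref{P2}, it vanishes identically.
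\end{proof}

\section{The local limit theorem in the cone}
\label{sec:cone}

In this last section we assume \ref{H2} and prove Proposition \ref{prop:cone}. By Proposition \ref{prop:free}(4), we may regard $\pi$ also as a $\cK$-invariant linear homomorphism from $(\fn,\star)$ to $V$, with $\pi(\Delta_n\gamma)=\pi(\gamma)/\sqrt n$.

We rely on the following theorem of Denisov and Wachtel \cite[Theorems 1 and 3]{DeWa15}, extended to all convex cones in \cite{DeWa19}. For a centered walk with scalar covariance and moments of all orders, and for $x\in K$,
\begin{equation}
\label{eq:DW}
\PP[\tau_x>n]\sim c(x)n^{-p/2},\qquad\PP[S_n/\sqrt n\in\cdot\mid\tau_x>n]\longrightarrow\mathsf m\quad\text{weakly},
\end{equation}
where $\mathsf m$ is a probability measure on $K$ with a positive density. This holds, with $c(x)>0$, as soon as the walk can go from $x$ arbitrarily deep into $K$ without leaving it. That is always the case here, since the support of $S_1$ contains a neighborhood of $0$. If there is no root, $\tau_x=\infty$ and \eqref{eq:DW} is trivial.

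\begin{lemma}
\label{lem:moments}
For all $a\geq0$, $x\in K$ and $n\geq1$,
\begin{equation*}
\EE[(1+|\Gamma_n|/\sqrt n)^a,\,\tau_x>n]\leq C_a(1+|x|)^pn^{-p/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $v\in K$, and take $k=\lceil C(1+|x|)^2\rceil$ with $C$ large. By \eqref{eq:DW}, the event $\{\tau_v>k,\ v+S_k\in x+K\}$ has probability at least $ck^{-p/2}$. Since $K+K\subset K$, the Markov property gives
\begin{equation*}
ck^{-p/2}\,\PP[\tau_x>n]\leq\PP[\tau_v>k+n]\leq Cn^{-p/2}.
\end{equation*}
This is the case $a=0$. It remains to treat $a>\max(p,1)$. Cut $[0,n]$ at the powers of $2$. The increment of $\Gamma$ over the piece starting at $2^i$ is independent of $\{\tau_x>2^i\}$. By Minkowski's inequality and Proposition \ref{prop:free}(1),
\begin{equation*}
\EE[|\Gamma_n|^a,\,\tau_x>n]^{1/a}\leq C(1+|x|)^{p/a}\sum_{1\leq2^i\leq n}2^{i(a-p)/(2a)}\leq C(1+|x|)^{p/a}n^{(a-p)/(2a)}.\qedhere
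\end{equation*}
\end{proof}

\begin{lemma}
\label{lem:meander}
The law of $\Delta_n\Gamma_n$ given $\{\tau_x>n\}$ converges weakly to a probability measure carried by $\pi^{-1}(K)$.
\end{lemma}

\begin{proof}
These laws are tight, by Lemma \ref{lem:moments}. Fix $\varepsilon\in(0,1)$, and let $k=\lfloor\varepsilon n\rfloor$. Given $\{\tau_x>k\}$, the variable $S_k/\sqrt n$ converges in law, by \eqref{eq:DW}. The process $\kappa(\Gamma_k)\Delta_n(\Gamma_k^{-1}\Gamma_{k+\lfloor nt\rfloor})$ converges jointly with it to an independent copy of $W$, because $\cK$ is compact and preserves the law of $W$. Staying in $K$ up to time $1-\varepsilon$ is a continuity event of positive probability for the limit. Hence the law of
\begin{equation*}
U_{n,\varepsilon}:=\kappa(\Gamma_k)\Delta_n(\Gamma_k^{-1}\Gamma_n)
\end{equation*}
given $\{\tau_x>n\}$ converges as $n\to\infty$.

On the other hand, for $b>0$ and $a>p$, Lemma \ref{lem:moments} gives
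\begin{equation*}
\limsup_{n\to\infty}\PP[|\Gamma_k|>b\sqrt n\mid\tau_x>n]\leq C(x)\,b^{-a}\varepsilon^{(a-p)/2}.
\end{equation*}
By \eqref{eq:product}, $\Delta_n\Gamma_n-U_{n,\varepsilon}$ therefore tends to $0$ in conditional probability, as $n\to\infty$ and then $\varepsilon\to0$. So all limit points of our laws coincide. The image of the limit under $\pi$ is $\mathsf m$.
\end{proof}

We use the version of $\omega_n^x(\gamma)$ obtained by integrating the product of the $n$ one-step densities over the paths from $e$ to $\gamma$ that stay in the cone. The identities below then hold at every point. For $x\in K$, let $v_t^x$ be the density of $W_t$, killed at the first time $\tau$ at which $x+\pi(W)$ leaves $K$. It is $\cK$-invariant. By Bony's principle, it is positive on the convex open set $\{u:x+\pi(u)\in K\}$.

\begin{lemma}
\label{lem:bulk}
Suppose that $k/n\to t>0$, $x_n/\sqrt n\to x\in K$ and $\Delta_n\gamma_n\to u$, with $x+\pi(u)\in K$. Then $n^{\delta/2}\omega_k^{x_n}(\gamma_n)\to v_t^x(u)$.
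\end{lemma}

\begin{proof}
Write $\tau_n$ for $\tau_{x_n}$. By the Markov property, for large $n$,
\begin{align*}
\omega_k^{x_n}(\gamma_n)&=\omega_k(\gamma_n)-\EE[\omega_{k-\tau_n}(\Gamma_{\tau_n}^{-1}\gamma_n),\,\tau_n<k],\\
v_t^x(u)&=v_t(u)-\EE[v_{t-\tau}(W_\tau^{-1}\star u),\,\tau<t].
\end{align*}
The endpoint is at distance at least $c\sqrt n$ from the complement of $K$, so $|\Gamma_{\tau_n}^{-1}\gamma_n|\geq c\sqrt n$. Proposition \ref{prop:free}(1), with $a=\delta+2$, gives
\begin{equation*}
n^{\delta/2}\omega_{k-\tau_n}(\Gamma_{\tau_n}^{-1}\gamma_n)\leq C(k-\tau_n)/n\leq C.
\end{equation*}
Realize the convergence of Proposition \ref{prop:free}(2) almost surely. A Brownian motion crosses a hyperplane as soon as it touches it. Hence $\tau_n/n\to\tau$, and $\Delta_n\Gamma_{\tau_n}\to W_\tau$ on $\{\tau<t\}$. Also $\PP[\tau=t]=0$. We conclude by bounded convergence, using Proposition \ref{prop:free}(3), formula \eqref{eq:product} and the $\cK$-invariance of $v_{t-\tau}$.
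\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
As in \cite{DeWa15}, we cut the path into three pieces and reverse the last one. Let $\gamma=(h,j)$, $y=x+\pi(h)\in K$ and $n=\lfloor k/3\rfloor$. With an independent reversed walk $\check\Gamma$ and its exit time $\check\tau_y$,
\begin{equation}
\label{eq:three}
\omega_k^x(\gamma)=\EE\bigl[\omega_{k-2n}^{x+S_n}(\Gamma_n^{-1}\gamma\,\check\Gamma_n),\,\tau_x>n,\,\check\tau_y>n\bigr].
\end{equation}

\emph{Proof of} (1). By Proposition \ref{prop:free}(1), the density inside \eqref{eq:three} is at most
\begin{equation*}
Ck^{-\delta/2}\,(1+|\gamma|/\sqrt k)^{-2}\,(1+|\Gamma_n|/\sqrt k)^2\,(1+|\check\Gamma_n|/\sqrt k)^2.
\end{equation*}
Apply Lemma \ref{lem:moments} to both walks, and use $|\gamma|\geq|j|$.

\emph{Proof of} (2). As $j/\sqrt k\to z$, the point $\Delta_k\gamma$ tends to some $u$ with $\pi(u)=0$, while $\kappa(\gamma)$ is constant. Condition on the two survival events in \eqref{eq:three}. By Lemma \ref{lem:meander}, $(\Delta_k\Gamma_n,\Delta_k\check\Gamma_n)$ converges in law to a pair $(U,\check U)$, with $\pi(U)$ and $\pi(\check U)$ in $K$. Lemma \ref{lem:bulk}, bounded convergence and \eqref{eq:DW} give
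\begin{equation*}
k^{p+\delta/2}\,\omega_k^x(\gamma)\longrightarrow3^pc(x)\check c(y)\,\EE\bigl[v_{1/3}^{\pi(U)}(U^{-1}\star u\star\kappa(\gamma)\check U)\bigr]>0.
\end{equation*}

\emph{Proof of} (3). The constants may now depend on $x$ and $r$, and we may assume that $l$ is large. Let $A_k$ be as in \eqref{eq:fixedx}. Choose $y\in K$ such that $y-x-\pi(h)\in K$ whenever $|h|\leq r$. On $A_k$, the reversed walk $S_{k-i}-S_k$, started at $y$, stays in $K$.

Let $B$ be the union of the two events
\begin{align*}
B_1&:=\{|g_i|>\max(l,i)^{1/10}\text{ for some }i\leq k/2+1\},\\
B_2&:=\{\chi(S_i)>-2i^{1/5}\text{ for some }\chi\in\cR\text{ and }l\leq i\leq k/2\}.
\end{align*}
Let $\check B$ be the same event for the increments $g_k^{-1},g_{k-1}^{-1},\dots$ Since $|S_k|\leq Cr$ on $A_k$, we have $A_k\setminus E_{k,l}\subset B\cup\check B$. Put $n=\lfloor3k/5\rfloor$, and condition on the first $n$ and the last $\lfloor k/5\rfloor$ increments. Lemma \ref{lem:nash} for the middle piece and Lemma \ref{lem:moments} for the last one give
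\begin{equation*}
\PP[A_k\cap B]\leq Ck^{-\delta/2}k^{-p/2}\,\PP[B,\,\tau_x>n].
\end{equation*}
The case of $\check B$ is symmetric. So it suffices to show that $k^{p/2}\PP[B,\tau_x>n]$ tends to $0$ as $l\to\infty$, uniformly in $k$.

For $B_1$, the Markov property at time $i$ and Lemma \ref{lem:moments} bound this quantity by
\begin{equation*}
C\sum_{i\geq1}\EE[(1+|S_i|)^p,\,|g_i|>\max(l,i)^{1/10}].
\end{equation*}
The sum tends to $0$, by the Cauchy--Schwarz inequality and the exponential tail of $|g_i|$.

For $B_2$, fix a root $\chi$ and a number $J\in\{l,2l,4l,\dots\}$ with $J\leq k/2$. Put $J'=\min(2J,\lfloor k/2\rfloor)$ and $J''=J'+\lfloor J/20\rfloor$. Let $F_J$ be the event that $\tau_x>J''$ and that $\chi(S_i)>-2i^{1/5}$ for some $i\in[J,J']$. At the first such time, the real walk $\chi(x+S_i)$ is within $CJ^{1/5}$ of $0$. By Lemma \ref{lem:moments} for a half-line, it stays negative during $\lfloor J/20\rfloor$ further steps with probability at most $CJ^{1/5-1/2}$. Hence $\PP[F_J]\leq CJ^{-p/2-3/10}$.

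Since $n-J''\geq ck$, the Markov property at time $J''$, the Cauchy--Schwarz inequality and Lemma \ref{lem:moments} yield
\begin{equation*}
k^{p/2}\,\PP[F_J,\,\tau_x>n]\leq C\,\EE[(1+|S_{J''}|)^p,F_J]\leq C\bigl(J^{p/2}\,\PP[F_J]\bigr)^{1/2}\leq CJ^{-3/20}.
\end{equation*}
The sum over $J$ and $\chi$ is $O(l^{-3/20})$. This proves (3), and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al02} G.~Alexopoulos, Centered densities on Lie groups of polynomial volume growth, \emph{Probab. Theory Related Fields} 124 (2002), 112--150.

\bibitem{AtNe78} K.~B.~Athreya and P.~Ney, A new approach to the limit theory of recurrent Markov chains, \emph{Trans. Amer. Math. Soc.} 245 (1978), 493--501.

\bibitem{BeBr23} T.~B\'enard and E.~Breuillard, Local limit theorems for random walks on nilpotent Lie groups, preprint (2023).

\bibitem{Bon69} J.-M.~Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969), 277--304.

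\bibitem{Bo81} P.~Bougerol, Th\'eor\`eme central limite local sur certains groupes de Lie, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981), 403--432.

\bibitem{Bo83} P.~Bougerol, Exemples de th\'eor\`emes locaux sur les groupes r\'esolubles, \emph{Ann. Inst. H. Poincar\'e Sect. B} 19 (1983), 369--391.

\bibitem{Co08} Y.~de Cornulier, Dimension of asymptotic cones of Lie groups, \emph{J. Topol.} 1 (2008), 342--361.

\bibitem{DeWa15} D.~Denisov and V.~Wachtel, Random walks in cones, \emph{Ann. Probab.} 43 (2015), 992--1044.

\bibitem{DeWa19} D.~Denisov and V.~Wachtel, Alternative constructions of a harmonic function for a random walk in a cone, \emph{Electron. J. Probab.} 24 (2019), Paper No.~92.

\bibitem{GaRa16} R.~Garbit and K.~Raschel, On the exit time from a cone for random walks with drift, \emph{Rev. Mat. Iberoam.} 32 (2016), 511--532.

\bibitem{Gu73} Y.~Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, \emph{Bull. Soc. Math. France} 101 (1973), 333--379.

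\bibitem{Gu80} Y.~Guivarc'h, Sur la loi des grands nombres et le rayon spectral d'une marche al\'eatoire, \emph{Ast\'erisque} 74 (1980), 47--98.

\bibitem{Ho19} R.~Hough, The local limit theorem on nilpotent Lie groups, \emph{Probab. Theory Related Fields} 174 (2019), 761--786.

\bibitem{Je73} J.~W.~Jenkins, Growth of connected locally compact groups, \emph{J. Funct. Anal.} 12 (1973), 113--127.

\bibitem{LPPe97} \'E.~Le Page and M.~Peign\'e, A local limit theorem on the semi-direct product of $\RR^{*+}$ and $\RR^d$, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 223--252.

\bibitem{LPPe99} \'E.~Le Page and M.~Peign\'e, Local limit theorems on some non unimodular groups, \emph{Rev. Mat. Iberoam.} 15 (1999), 117--141.

\bibitem{Lo01} V.~Losert, On the structure of groups with polynomial growth II, \emph{J. London Math. Soc.} 63 (2001), 640--654.

\bibitem{Lo20} V.~Losert, On the structure of groups with polynomial growth III, \emph{J. Algebra} 554 (2020), 1--40.

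\bibitem{Nu78} E.~Nummelin, A splitting technique for Harris recurrent Markov chains, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 309--318.

\bibitem{Os02} D.~Osin, Exponential radicals of solvable Lie groups, \emph{J. Algebra} 248 (2002), 790--805.

\bibitem{Ra78} A.~Raugi, Th\'eor\`eme de la limite centrale sur les groupes nilpotents, \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978), 149--172.

\bibitem{Va96} N.~Th.~Varopoulos, Analysis on Lie groups, \emph{Rev. Mat. Iberoam.} 12 (1996), 791--917.

\bibitem{Va99} N.~Th.~Varopoulos, Potential theory in conical domains, \emph{Math. Proc. Cambridge Philos. Soc.} 125 (1999), 335--384.

\bibitem{Va20} N.~Th.~Varopoulos, \emph{Potential Theory and Geometry on Lie Groups}, Cambridge University Press, 2020.

\bibitem{VSC92} N.~Th.~Varopoulos, L.~Saloff-Coste and T.~Coulhon, \emph{Analysis and Geometry on Groups}, Cambridge University Press, 1992.

\end{thebibliography}

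\end{document}
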